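\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Qan}{\widehat{\mathbb{Q}}^{an}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\Var}{Var}

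\title{The annealed spectral sample of a spin glass\\ and temperature chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove temperature chaos for Ising spin glasses with Gaussian couplings and finite connectivity, at every pair of distinct positive temperatures. For the Edwards--Anderson model on $\Z^d$, the bond overlap between two samples with the same disorder and different temperatures has vanishing thermal fluctuations. The same is true of the spin overlap in a random field, and the domain walls at the two temperatures are asymptotically orthogonal. For the Viana--Bray model, the spin overlap tends to zero, whatever the mean degree.

The proofs use the annealed spectral sample, which was introduced by Vanneuville for Voronoi percolation. The main estimate says that the high-frequency parts of two thermodynamic quantities are almost orthogonal as soon as their temperatures differ.
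\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Models and main results}

A spin glass exhibits \textbf{temperature chaos} if two equilibrium configurations, sampled in the same disorder at two different temperatures, are essentially unrelated at large scales, however close the temperatures are. This was predicted for short-range models by Fisher and Huse \cite{FH86,FH88} and by Bray and Moore \cite{BM87}. We prove it for several observables of two standard models, which we now define.

Let $\Gamma=(V,E)$ be a finite simple graph and let $h\geq 0$. The \textbf{disorder} consists of independent standard Gaussian variables $(J_e)_{e\in E}$ and $(g_v)_{v\in V}$. For $\sigma\in\{-1,1\}^V$ and $e=uv$, put $\sigma_e=\sigma_u\sigma_v$. The Gibbs measure at inverse temperature $\beta$ gives to $\sigma$ the weight
\[
\frac{1}{Z_\beta}\exp\Big(\beta\sum_{e\in E}J_e\sigma_e+\beta h\sum_{v\in V}g_v\sigma_v\Big).
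\]
When $\Gamma$ is a box or a torus of $\Z^d$, this is the \textbf{Edwards--Anderson model} \cite{EA75}.

Throughout the paper, \textbf{$\beta$ and $\beta'$ are two distinct fixed numbers in $]0,+\infty[$}. Given the disorder, we sample $\sigma$ at $\beta$ and $\tau$ at $\beta'$, independently of each other. We write $\langle\cdot\rangle$ for the average over $(\sigma,\tau)$ and $\E$ for the average over the disorder. The \textbf{bond overlap} and the \textbf{spin overlap} are
\[
Q=\frac1{|E|}\sum_{e\in E}\sigma_e\tau_e\,,\qquad R=\frac1{|V|}\sum_{v\in V}\sigma_v\tau_v\,.
\]
Our first result holds on every graph of bounded degree. It therefore covers the Edwards--Anderson model in all dimensions, with free or periodic boundary conditions.

\begin{thm}\label{t.EA}
Fix $h\geq0$ and $\Delta<+\infty$. Along any sequence of graphs with $|V|\to+\infty$ and all degrees in $\{1,\dots,\Delta\}$,
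\[
\E\big\langle (Q-\langle Q\rangle)^2\big\rangle\longrightarrow 0\,.
\]
If $h>0$, then also $\E\big\langle (R-\langle R\rangle)^2\big\rangle\to0$.
\end{thm}

Thus, for typical disorder, the law of the overlap between two temperatures is close to a point mass. At a single temperature, the failure of this property is the usual signature of replica symmetry breaking, and it is debated whether this failure occurs on $\Z^d$. The next theorem concerns a quantity whose analogue at a single temperature equals $1$ in every scenario.

Take $h=0$ and let $\Gamma$ be the torus $(\Z/L\Z)^d$, with $d\geq2$ and $L\geq4$ even. For $j\in\Z/L\Z$, let $\mathcal C_j$ be the set of edges along which the first coordinate passes from $j$ to $j+1$. Let $Z_\beta^{anti}$ be the partition function obtained by reversing the signs of the couplings in $\mathcal C_0$. The \textbf{twist free energy} and the \textbf{domain wall} are
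\[
X_\beta=\log Z_\beta-\log Z^{anti}_\beta\,,\qquad \calD^\beta_e=\frac1\beta\,\frac{\partial X_\beta}{\partial J_e}\,.
\]
For $e\notin\mathcal C_0$, $\calD_e^\beta$ is the difference between the means of $\sigma_e$ under periodic and antiperiodic boundary conditions. As $\beta\to+\infty$, $\calD^\beta_e$ tends to $\pm2$ on the interface between the two ground states and to $0$ elsewhere.

\begin{thm}\label{t.wall}
There is a sequence $\eps_L\to0$, depending only on $d,\beta,\beta'$, such that
\[
\Big|\E\sum_{e}\calD_e^\beta\,\calD_e^{\beta'}\Big|\leq\eps_L\,\Big(\E\sum_e(\calD_e^\beta)^2\Big)^{1/2}\Big(\E\sum_e(\calD_e^{\beta'})^2\Big)^{1/2}.
\]
\end{thm}

In the second model, $h=0$ and $\Gamma$ is an Erd\H{o}s--R\'enyi graph $G(n,p_n)$ with $np_n\to c\in\,]0,+\infty[$. This is the \textbf{Viana--Bray model} \cite{VB85}. Here $\E$ also averages over the graph.

\begin{thm}\label{t.VB}
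In the Viana--Bray model, for every $c>0$, we have $\E\langle R^2\rangle\to0$ as $n\to+\infty$.
\end{thm}

This confirms, for Gaussian couplings, the temperature chaos predicted by Parisi and Rizzo \cite{PR10} for diluted mean-field models.

We do \emph{not} prove that $\E\langle R^2\rangle\to0$ on $\Z^d$ in zero field. Remark~\ref{r.open} explains what is missing. The proofs use a compactness argument and give no rate of convergence.

\subsection{Previous results on chaos in spin glasses}

\paragraph{Chaos in the disorder.} Suppose that $\tau$ is sampled with the couplings $\rho J+\sqrt{1-\rho^2}\,J'$, where $J'$ is an independent copy of $J$ and $\rho\in\,]0,1[$ is fixed. Chatterjee \cite{Cha09} proved that the thermal fluctuations of $Q$ then vanish, a property called quenched chaos. Chen and Panchenko \cite{CP17} gave a short proof which also allows two different temperatures, but which still needs $\rho<1$. Theorem~\ref{t.EA} is the case $\rho=1$.

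Disorder chaos for the spin overlap was proved by Chatterjee \cite{Cha23} for ground states of the Edwards--Anderson model, and by Chen, Kim and Sen \cite{CKS} at positive temperature and for diluted models (see also \cite{CP18}). These authors use the gauge symmetry to show that spin correlations have no Hermite coefficients of low degree. We borrow this observation in the proofs of Theorems~\ref{t.wall} and~\ref{t.VB}.

\paragraph{Chaos in the temperature.} Temperature chaos has been proved for families of fully connected mixed $p$-spin models \cite{CP13,Che14,Pan16,BSZ20}. These proofs rest on tools that are specific to mean-field theory. It fails for pure spherical models at low temperature \cite{Sub17}, so it is not a formal consequence of disorder chaos. For directed polymers, see the recent work of Ganguly, Ginsburg and Himwich \cite{GGH26}. We know of no earlier proof of any form of temperature chaos for the Edwards--Anderson model or for the Viana--Bray model.

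\subsection{The annealed spectral sample}

Garban, Pete and Schramm \cite{GPS10} regard the squared Fourier coefficients of a Boolean function as the law of a random set, the \textbf{spectral sample}. For Voronoi percolation, Vanneuville \cite{Van19} conditions on the tiling, expands in the colors, and averages the resulting measure over the tiling. He uses this \textbf{annealed spectral sample} to study a dynamics that the Fourier basis does not diagonalise. Decorrelation is obtained by showing that the spectral sample and its perturbed version are nearly singular, an approach that goes back to \cite{BGS13,GV19}.

We follow the same plan. The graph and the moduli $|J_e|$ replace the tiling, and the signs of the couplings replace the colors. The new ingredient is the source of the singularity. It comes from the position of the complex poles of a Gibbs average, seen as a function of the couplings at one vertex.

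\subsection{Some notations}

We write $(F,F')=\E[FF']$ and $\|F\|=(F,F)^{1/2}$, and we use the same notations in the Gaussian spaces $L^2(\gamma)$ that appear below. The Euclidean norm is $|\cdot|$ and the $\ell^1$ norm is $|\cdot|_1$. We abbreviate $\partial/\partial J_e$ as $\partial_e$. The graph $\Gamma-w$ is obtained by deleting the vertex $w$ and its edges.

\subsection{Organization of the paper}

\begin{itemize}
\item Section~\ref{s.ann} defines the annealed spectral sample, states the main spectral estimate (Theorem~\ref{t.spec}), and deduces the three theorems from it.
\item Section~\ref{s.proofs} proves the spectral estimate.
\item Two elementary computations are left to Appendices~\ref{a.var} and~\ref{a.mod}.
\end{itemize}

\section{The annealed spectral sample of a spin glass}\label{s.ann}

\subsection{Definition of the annealed spectral sample}\label{ss.def}

The spectral estimates are stated in zero field, in the following setting. The graph $\Gamma$ is a possibly random graph on a fixed finite vertex set. We are also given a possibly random set $W$ of \textbf{pairwise non-adjacent} vertices, whose degrees lie in $\{1,\dots,\Delta\}$. The other degrees are arbitrary. Given $(\Gamma,W)$, the couplings are independent centered Gaussian variables, with variances in a fixed finite subset of $]0,+\infty[$. Unless stated otherwise, constants depend only on this subset, $\Delta$, $\beta$ and $\beta'$.

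The \textbf{environment} is $\eta=(\Gamma,W,(|J_e|)_{e})$. Given $\eta$, the signs of the couplings are independent and uniform. Hence every square integrable function $F$ of $(\Gamma,W,J)$ can be written as
\[
F=\sum_{S\subseteq E}\widehat{F^\eta}(S)\,\chi_S\,,\qquad \chi_S=\prod_{e\in S}\sgn(J_e)\,.
\]

\begin{defi}[after \cite{Van19}]
The (un-normalized) law of the \textbf{annealed spectral sample} of $F$ is the measure on pairs $(\eta,S)$ given by
\[
\Qan_F[A]=\E\Big[\sum_{S\subseteq E}\widehat{F^\eta}(S)^2\,\un_{(\eta,S)\in A}\Big].
\]
\end{defi}

The following observation is immediate from the uniqueness of the expansion. Suppose that reversing the signs of the couplings in a set $\mathcal C\subseteq E$ changes $F$ into $-F$ (respectively leaves $F$ unchanged). Then
\begin{equation}\label{e.gauge}
\widehat{F^\eta}(S)=0\quad\text{unless $|S\cap\mathcal C|$ is odd (respectively even).}
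\end{equation}

We measure the size of $S$ by counting stars. The \textbf{star} of $w\in W$ is the set of edges incident to $w$. Stars are pairwise disjoint, and we let $|S|_W$ be the number of stars that meet $S$. Let $x_w$ be the vector of couplings in the star of $w$, and let $\gamma_w$ be its law. We call $\gamma_w$ the \textbf{type} of $w$. There are finitely many possible types.

Let $\zeta$ consist of $\Gamma$, $W$ and the couplings outside the stars. Given $\zeta$, the vectors $x_w$ are independent. Let $\E_w$ denote integration over $x_w$ and put $I_w=\mathrm{Id}-\E_w$. These are commuting orthogonal projections, and they give the Hoeffding decomposition
\[
F=\sum_{U\subseteq W}F_U\,,\qquad F_U=\prod_{w\in U}I_w\prod_{w\in W\setminus U}\E_w\;F\,.
\]
We write $\Pi_jF=\sum_{|U|=j}F_U$, and we define $\Pi_{\leq N}$ and $\Pi_{>N}$ accordingly.

\begin{lem}\label{l.low}
For every $N$, we have $\|\Pi_{\leq N}F\|^2\leq\Qan_F\big[\,|S|_W\leq N\,\big]$.
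\end{lem}
\begin{proof}
If $S$ contains an edge $e$ of the star of $w$, then $\widehat{F^\eta}(S)\chi_S$ is odd in $J_e$, so it is fixed by $I_w$. Therefore $\Pi_{\leq N}$ annihilates every term with $|S|_W>N$. The sum of the remaining terms has squared norm $\Qan_F[|S|_W\leq N]$.
\end{proof}

A \textbf{local operator} at $w$ is a bounded operator $A_w$ on the space $L^2_0(\gamma_w)$ of functions with mean zero. It may depend on $\zeta$. We let it act on $F$ by applying it to $I_wF$, viewed as a function of $x_w$. It preserves each component of the Hoeffding decomposition and annihilates $F_U$ when $w\notin U$. In particular, it commutes with every $\Pi_j$.

\subsection{Why is a large spectral sample not enough?}

When the couplings are resampled, each Hoeffding component is multiplied by a factor that decays with its size. A large spectral sample then gives disorder chaos. A change of temperature has no such effect in general. For instance, the product of the signs along a long path has a large spectral sample and does not depend on $\beta$. We therefore need to use the way in which thermodynamic quantities depend on one star.

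Fix a type $\gamma$, which is a Gaussian measure on $\R^k$. Let $\Theta$ be the compact set of pairs $\theta=(\pi,s)$, where $s\in\{-1,1\}^k$ and $\pi$ is a probability measure on $\{-1,1\}^k$ which is invariant under $s\mapsto-s$. For $x\in\R^k$, put
\[
z_\pi(x)=\sum_{s}\pi(s)e^{\beta s\cdot x}\,,\qquad\psi_{\theta}(x)=\frac{e^{\beta s\cdot x}}{z_\pi(x)}\,.
\]
We define a subset of $L^2_0(\gamma)$ by
\[
K_\beta=\Big\{\int_\Theta\big(\psi_\theta-\gamma(\psi_\theta)\big)\,\nu(d\theta)\;:\;\nu\text{ is a signed measure of total variation at most }1\Big\}.
\]

\begin{defi}
A square integrable function $F$ is \textbf{$\beta$-regular} with moduli $(\lambda_w)_{w\in W}$ if the following holds for every $w\in W$. The random variable $\lambda_w\geq0$ does not depend on $x_w$ and, for all values of the other variables, the function $x_w\mapsto I_wF$ belongs to $\lambda_wK_\beta$. We then write
\[
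\calL(F)=\E\sum_{w\in W}\lambda_w^2\,.
\]
\end{defi}

\begin{lem}\label{l.reg}
The following functions are $\beta$-regular.
\begin{itemize}
\item[i)] The Gibbs average at $\beta$ of a function $O(\sigma)$ with $|O|\leq1$, with $\lambda_w=1$.
\item[ii)] The function $\log Z_\beta-\sum_e\log\cosh(\beta J_e)$, with $\lambda_w=2$.
\item[iii)] On the torus, the twist free energy $X_\beta$, with $\calL(X_\beta)\leq C\,\E\sum_e(\partial_eX_\beta)^2$.
\end{itemize}
\end{lem}

This lemma is proved in Subsection~\ref{ss.prelim}.

\subsection{Main results on the annealed spectral sample}

In the two statements below, $F$ is $\beta$-regular and $F'$ is $\beta'$-regular. The integer $N$ does not depend on $F$, on $F'$, or on the law of $(\Gamma,W)$.

\begin{thm}\label{t.spec}
For every $\eps>0$ and every sufficiently large $N$, the following holds. If $(B_w)_{w\in W}$ are local operators of norm at most $1$, then
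\[
\Big|\Big(\Pi_{>N}F,\ \sum_{w\in W}B_w\,\Pi_{>N}F'\Big)\Big|\leq\eps\sqrt{\calL(F)\calL(F')}\,.
\]
\end{thm}

\begin{cor}\label{c.spec}
For every $\eps>0$ there exists $N$ such that the following holds. If $E_0$ is a $\zeta$-measurable set of edges, each of which belongs to a star, then
\[
\Big|\E\sum_{e\in E_0}\partial_eF\,\partial_eF'\Big|\leq\eps\sqrt{\calL(F)\calL(F')}+N^2\,\|\Pi_{\leq N}F\|\,\|\Pi_{\leq N}F'\|\,.
\]
\end{cor}

Both are proved in Subsection~\ref{ss.main}.

\subsection{Proofs of temperature chaos}

\begin{proof}[Proof of Theorem~\ref{t.EA} using Corollary~\ref{c.spec}]
If $h>0$, add a vertex $*$ and join it to each $v\in V$ by an edge with coupling $hg_v$. In the zero-field model on this larger graph, $(\sigma_v\sigma_*)_{v\in V}$ has the law of the original spins. Hence $Q$ and $R$ are both of the form
\[
\frac1n\sum_{e\in E_0}\sigma_e\tau_e\,,\qquad n=|E_0|\geq|V|/2\,,
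\]
where $E_0$ is either the set of original edges or the set of new edges. The vertices of $V$ have degree at most $\Delta+1$.

For $e,f\in E_0$, let $m_e=\langle\sigma_e\rangle$ and $C_{ef}=\langle\sigma_e\sigma_f\rangle-m_em_f$. Define $m'$ and $C'$ in the same way from $\tau$. Since $\sigma$ and $\tau$ are independent given the disorder, the thermal variance of $\sum_{e\in E_0}\sigma_e\tau_e$ equals
\begin{equation}\label{e.three}
\tr(CC')+m'\cdot Cm'+m\cdot C'm\,.
\end{equation}

Partition $V$ into sets $W_0,\dots,W_\Delta$ of pairwise non-adjacent vertices. Partition $E_0$ into sets $E_0^0,\dots,E_0^\Delta$ so that each edge of $E_0^i$ has an endpoint in $W_i$. Fix $e\in E_0$ and $\eps>0$. We apply Corollary~\ref{c.spec} with $W_i$ and $E_0^i$ to the functions $m_e$ and $m'_e$. They are bounded by $1$, and by Lemma~\ref{l.reg} they are regular with $\calL=|W_i|$. Since $\partial_fm_e=\beta C_{ef}$, summing over $i$ gives
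\[
\beta\beta'\,\Big|\E\sum_{f\in E_0}C_{ef}C'_{ef}\Big|\leq\eps|V|+(\Delta+1)N^2\,.
\]
Summing over $e$, we obtain that $\E\tr(CC')=o(n^2)$. By Lemma~\ref{l.var}, the last two terms of \eqref{e.three} then also have expectation $o(n^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.wall} using Corollary~\ref{c.spec}]
Let $W$ be the set of vertices whose coordinates have an even sum. Each edge belongs to exactly one star.

Flipping all the spins between $\mathcal C_0$ and $\mathcal C_j$ reverses the signs of $\sigma_e$ for $e\in\mathcal C_0\cup\mathcal C_j$ and for no other edge (here $j\neq0$). It follows that, for every $j$, reversing the couplings in $\mathcal C_j$ exchanges $Z_\beta$ and $Z_\beta^{anti}$. By \eqref{e.gauge}, the annealed spectral sample of $X_\beta$ meets each of the $L$ sets $\mathcal C_j$. A star meets only two of them, so $|S|_W\geq L/2$. By Lemma~\ref{l.low}, $\Pi_{\leq N}X_\beta=0$ whenever $L>2N$.

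For such $L$, Corollary~\ref{c.spec} with $E_0=E$ gives
\[
\Big|\E\sum_e\partial_eX_\beta\,\partial_eX_{\beta'}\Big|\leq\eps\sqrt{\calL(X_\beta)\calL(X_{\beta'})}\,.
\]
We conclude with Item~iii) of Lemma~\ref{l.reg}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.VB} using Theorem~\ref{t.spec}]
The idea is to read the correlation between two typical spins from the dependence of the free energy on a star of degree $2$. We work on a graph $\Gamma\sim G(n+1,p_n)$ with vertex set $\{0,\dots,n\}$. Fix $\Delta\geq2$ so large that
\begin{equation}\label{e.Delta}
2c\sqrt q\leq\tfrac12\,,\qquad\text{where }q=\Pro[\mathrm{Poisson}(c)>\Delta-2]\,.
\end{equation}
Mark each vertex with probability $1/2$, independently of everything else. Let $W$ be the set of marked vertices which have no marked neighbor and whose degree lies in $\{1,\dots,\Delta\}$. Let $F$ and $F'$ be the functions of Item~ii) of Lemma~\ref{l.reg} at $\beta$ and $\beta'$. Then $\calL(F),\calL(F')\leq4(n+1)$.

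If $w\in W$ has degree $2$, let $B_w$ be the orthogonal projection on the function $\chi(x)=\sgn(x_1)\sgn(x_2)$. For all other vertices, let $B_w=0$.

\medskip
\noindent\textbf{A. Computation of $B_wF$.} Suppose that $w$ has exactly two neighbors $u$ and $v$. Let $f_w$ and $f'_w$ be the Gibbs averages of $\sigma_u\sigma_v$ in $\Gamma-w$, at $\beta$ and at $\beta'$. Write $x_w=(x_1,x_2)$ and $t_i=\tanh(\beta x_i)$. Summing over $\sigma_w$ shows that $F-\log(1+t_1t_2f_w)$ does not depend on $x_w$. Hence, if $w\in W$,
\[
B_wF=\chi(x_w)\,\vartheta_\beta(f_w)\,,\qquad\text{where}\quad\vartheta_\beta(f)=\E\artanh\big(|t_1t_2|f\big)=\sum_{i\text{ odd}}\frac{\E|t_1t_2|^i}{i}\,f^i\,.
\]
The coefficients of this series are positive, and $\vartheta_\beta(1)\leq\E\artanh|t_1|\leq\beta$.

Let $f^{uv}$ and $f'^{uv}$ be the Gibbs averages of $\sigma_u\sigma_v$ at $\beta$ and $\beta'$ in $\Gamma-0$, which has law $G(n,p_n)$. The neighbors of $0$ are independent of $\Gamma-0$. By exchangeability,
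\begin{equation}\label{e.total}
\sum_w(F,B_wF')=\frac{n+1}{8}\;\Pro[\deg0=2]\;\E\big[\vartheta_\beta(f^{12})\,\vartheta_{\beta'}(f'^{12})\big].
\end{equation}
Moreover, $\Pro[\deg0=2]\to c^2e^{-c}/2>0$.

\medskip
\noindent\textbf{B. The low frequencies.} We claim that, for each fixed $N$,
\begin{equation}\label{e.lowVB}
\|\Pi_{\leq N}B_0F\|\longrightarrow0\quad\text{as }n\to+\infty\,.
\end{equation}
We have $B_0F=\un_{0\in W}\Psi$, where $\Psi=\un_{\deg0=2}\,\chi(x_0)\vartheta_\beta(f_0)$ does not depend on the marks. The function $\Psi$ is odd in each of the two couplings at $0$. Since $\vartheta_\beta$ is odd, $\Psi$ is unchanged when all the couplings at any one vertex are reversed. By \eqref{e.gauge}, its spectral sample $S$ contains the two edges at $0$, and every vertex has even degree in $S$. Therefore $S$ contains a cycle through $0$.

For $r\geq2$, let $\mathcal G_r$ be the event that the following two properties hold:
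\begin{itemize}
\item the ball of radius $r+1$ around $0$ induces a tree in $\Gamma$;
\item on every self-avoiding path $(0,v_1,\dots,v_r)$, at least $r/2$ of the $v_i$ have degree at most $\Delta$.
\end{itemize}
As $n\to+\infty$, this ball converges in law to the corresponding ball of a Galton--Watson tree with Poisson($c$) offspring. In that tree there are on average $c^r$ paths of length $r$ from the root. Along a given path, the numbers of additional children are independent Poisson($c$) variables. By \eqref{e.Delta},
\[
\limsup_{n\to+\infty}\Pro[\mathcal G_r^c]\leq c^r2^rq^{r/2}\leq2^{-r}.
\]

On $\mathcal G_r$, a cycle through $0$ must leave the ball, so $S$ contains a self-avoiding path $(0,v_1,\dots,v_r)$. We can choose at least $r/6$ vertices $v_i$ of degree at most $\Delta$ whose indices are congruent modulo $3$. Their closed neighborhoods are pairwise disjoint. Given $\Gamma$ and the moduli of the couplings, they thus belong to $W$ independently, each with probability at least $2^{-\Delta-1}$. The Fourier coefficients of $\Psi$ do not depend on the marks, and their squares sum to at most $\beta^2$. Lemma~\ref{l.low} therefore gives
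\[
\limsup_{n\to+\infty}\|\Pi_{\leq N}B_0F\|^2\leq\beta^2\Big(2^{-r}+\Pro\big[\mathrm{Bin}(\lceil r/6\rceil,2^{-\Delta-1})\leq N\big]\Big).
\]
Letting $r\to+\infty$ proves \eqref{e.lowVB}.

\medskip
\noindent\textbf{C. Conclusion.} Each $B_w$ is an orthogonal projection which commutes with $\Pi_{\leq N}$, and $|B_wF'|\leq\beta'$. Given $\eps>0$, Theorem~\ref{t.spec} and exchangeability provide $N$ such that
\[
\Big|\sum_w(F,B_wF')\Big|\leq4\eps(n+1)+(n+1)\,\beta'\,\|\Pi_{\leq N}B_0F\|\,.
\]
With \eqref{e.total} and \eqref{e.lowVB}, this shows that $\E[\vartheta_\beta(f^{12})\vartheta_{\beta'}(f'^{12})]\to0$. The diagonal terms being negligible, we deduce that
\begin{equation}\label{e.avg}
\frac1{n^2}\sum_{u,v=1}^n\E\big[\vartheta_\beta(f^{uv})\,\vartheta_{\beta'}(f'^{uv})\big]\longrightarrow0\,.
\end{equation}
Finally, take independent samples $\sigma^1,\dots,\sigma^i$ at $\beta$ and $\tau^1,\dots,\tau^j$ at $\beta'$, in the graph $\Gamma-0$. Then
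\[
\frac1{n^2}\sum_{u,v}(f^{uv})^i(f'^{uv})^j=\Big\langle\Big(\frac1n\sum_u\sigma^1_u\cdots\sigma^i_u\,\tau^1_u\cdots\tau^j_u\Big)^2\Big\rangle\geq0\,.
\]
Expanding $\vartheta_\beta$ and $\vartheta_{\beta'}$ thus writes the left-hand side of \eqref{e.avg} as a sum of non-negative terms. The term $i=j=1$ is $\E\langle R^2\rangle$ times a positive constant. This ends the proof.
\end{proof}

\begin{rem}\label{r.open}
On $\Z^d$ in zero field, one would like to apply Theorem~\ref{t.spec} to $F=\langle\sigma_u\sigma_v\rangle$, whose spectral sample connects $u$ to $v$. However, the theorem controls a correlation in which each component is weighted by its size, with an error proportional to $\calL(F)$. To remove the weight, we would need to know that $\calL(F)$ is not much larger than the typical size of the spectral sample, and we have no such bound. In the Viana--Bray model the difficulty disappears, because correlations between typical spins already appear in the local variations of the free energy.
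\end{rem}

\section{Proofs of the spectral estimates}\label{s.proofs}

\subsection{Preliminary results}\label{ss.prelim}

Fix a type $\gamma$. Since $\pi$ is symmetric, $z_\pi(x)=\sum_s\pi(s)\cosh(\beta s\cdot x)\geq1$. Direct differentiation then gives
\[
0<\psi_\theta(x)\leq e^{\beta|x|_1}\,,\qquad|\partial_i\psi_\theta|\leq2\beta\psi_\theta\,,\qquad|\partial_i\partial_j\psi_\theta|\leq5\beta^2\psi_\theta\,.
\]
So the elements of $K_\beta$ are smooth, and they are uniformly bounded in $L^2(\gamma)$ together with their first and second derivatives.

Let $P_m$ be the orthogonal projection of $L^2_0(\gamma)$ on the polynomials of degree at most $m$. Expanding in Hermite polynomials, we obtain a constant $\kappa$ such that, for every type, every $\varphi\in K_\beta\cup K_{\beta'}$ and every $m\geq1$,
\begin{equation}\label{e.trunc}
\|\varphi\|^2\leq\kappa\,,\qquad\|\varphi-P_m\varphi\|^2\leq\frac\kappa m\,,\qquad\int|\nabla(\varphi-P_m\varphi)|^2\,d\gamma\leq\frac\kappa m\,.
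\end{equation}

The set $K_\beta$ is convex and symmetric. The map $\theta\mapsto\psi_\theta$ is continuous from $\Theta$ to $L^2(\gamma)$. Hence $K_\beta$ is weakly compact, being the image of the unit ball of measures on $\Theta$ under a map that is continuous from the weak-$*$ topology to the weak topology.

\begin{proof}[Proof of Lemma~\ref{l.reg}]
Fix $w\in W$, of degree $k$, and write $x=x_w$. Let $\pi$ be the law of the spins of the $k$ neighbors of $w$ under the Gibbs measure of $\Gamma-w$. It is symmetric and does not depend on $x$. Summing over $\sigma_w$ gives
\begin{equation}\label{e.cavity}
Z_\beta=2\,Z_\beta(\Gamma-w)\,z_\pi(x)\,.
\end{equation}

\noindent i) In the same way, the Gibbs average of $O$ equals
\[
\sum_{\epsilon=\pm1}\sum_s\tfrac12\,\pi(s)\,o(\epsilon,s)\,\psi_{(\pi,\epsilon s)}(x)\,.
\]
Here $o(\epsilon,s)\in[-1,1]$ is the conditional mean of $O$ given that $\sigma_w=\epsilon$ and that the neighbors of $w$ have spins $s$. It does not depend on $x$. The absolute values of the coefficients sum to at most $1$.

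\medskip
\noindent ii) For two symmetric laws $\pi_0$ and $\pi_1$, put $\pi_t=(1-t)\pi_0+t\pi_1$. Then
\begin{equation}\label{e.interp}
\log z_{\pi_1}-\log z_{\pi_0}=\int_0^1\sum_s\big(\pi_1(s)-\pi_0(s)\big)\,\psi_{(\pi_t,s)}\,dt\,.
\end{equation}
After centering, this function belongs to $|\pi_1-\pi_0|_1\,K_\beta$. We take $\pi_1=\pi$, and we let $\pi_0$ be uniform, so that $z_{\pi_0}(x)=\prod_i\cosh(\beta x_i)$. The claim follows from \eqref{e.cavity}.

\medskip
\noindent iii) Formula \eqref{e.cavity} also holds for $Z^{anti}_\beta$, with another symmetric law. (If the $i$-th edge of the star lies in $\mathcal C_0$, we absorb its sign by changing $s_i$ into $-s_i$.) Thus $X_\beta$ is of the form \eqref{e.interp}, up to a term that does not depend on $x$, and we can take $\lambda_w=|\pi_1-\pi_0|_1$. By Lemma~\ref{l.mod} and the Gaussian Poincar\'e inequality,
\[
\lambda_w^2\leq C\,\E_w\big[(I_wX_\beta)^2\big]\leq C\,\E_w\sum_{e\ni w}(\partial_eX_\beta)^2.
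\]
It remains to take expectations and to sum over the stars, which are disjoint.
\end{proof}

\subsection{Proof of the main estimate}\label{ss.main}

The proof has three steps. The first two concern a single star, and the third passes to many stars.

\paragraph{Step 1. Two temperatures have no local function in common.} This is the only place where we use that $\beta\neq\beta'$.

\begin{lem}\label{l.disjoint}
For every type, $K_\beta\cap K_{\beta'}=\{0\}$.
\end{lem}
\begin{proof}
We may assume that $\beta<\beta'$. Let $\varphi\in K_\beta\cap K_{\beta'}$. Its two integral representations are continuous, so they agree everywhere on $\R^k$. Fix real numbers $x_2,\dots,x_k$, put $r=\sum_{i\geq2}|x_i|$, and regard $\varphi$ as a function of $y=x_1$.

Since $\pi$ is symmetric, it gives mass $1/2$ to each of the events $\{s_1=1\}$ and $\{s_1=-1\}$. Hence
\[
z_\pi=ae^{\beta y}+be^{-\beta y}\qquad\text{with }a,b\in\big[\tfrac12e^{-\beta r},\tfrac12e^{\beta r}\big].
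\]
As a function of $\xi=e^{2\beta y}$, $\psi_\theta$ is a multiple of $\xi/(a\xi+b)$ or of $1/(a\xi+b)$. Its only pole on the Riemann sphere is $-b/a$, which lies in the segment
\[
\mathcal S_\beta=[-e^{2\beta r},-e^{-2\beta r}]\,.
\]
Outside this segment, these functions are locally bounded, uniformly in $\theta$. Integrating over $\theta$, we obtain
\[
\varphi(y)=\Phi(e^{2\beta y})=\Phi'(e^{2\beta'y})\qquad(y\in\R)\,,
\]
where $\Phi$ and $\Phi'$ are two functions that are holomorphic on the Riemann sphere minus $\mathcal S_\beta$ and minus $\mathcal S_{\beta'}$ respectively.

The function $\Phi(e^{2\beta y})$ is holomorphic in the strip $|\mathrm{Im}\,y|<\pi/(2\beta)$.\footnote{In this paragraph, $\pi$ is the usual constant.} The function $\Phi'(e^{2\beta'y})$ is holomorphic outside the horizontal slits
\[
[-r,r]+\frac{i\pi}{2\beta'}(2l+1)\,,\qquad l\in\Z\,.
\]
The strip minus these slits is connected, so the two functions agree on it. Since $\beta<\beta'$, the slit with $l=0$ lies inside the strip. Therefore $\Phi'(e^{2\beta'y})$ extends holomorphically across this slit. The map $y\mapsto e^{2\beta'y}$ sends a neighborhood of the slit biholomorphically onto a neighborhood of $\mathcal S_{\beta'}$. It follows that $\Phi'$ extends holomorphically to the entire Riemann sphere, and so it is constant.

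Thus $\varphi$ does not depend on $x_1$. The same argument applies to each coordinate, so $\varphi$ is constant. Its mean is zero, hence $\varphi=0$.
\end{proof}

\paragraph{Step 2. An operator that distinguishes the two temperatures.}

\begin{lem}\label{l.T}
For every type $\gamma$ and every $\delta>0$, there is a bounded operator $T$ on $L^2_0(\gamma)$ such that
\[
\|\varphi-T\varphi\|\leq\delta\quad\text{for all }\varphi\in K_\beta\,,\qquad\|T\varphi'\|\leq\delta\quad\text{for all }\varphi'\in K_{\beta'}\,.
\]
\end{lem}
\begin{proof}
We use the following case of Sion's minimax theorem \cite{Sio58}. If a function on a product of two convex sets is affine and continuous in each variable, and one of the sets is compact, then the infimum over one set and the supremum over the other can be exchanged.

Let $u\in L^2_0(\gamma)$. We apply this with the weakly compact set $K_\beta\times K_{\beta'}$:
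\begin{align*}
\inf_{v\in L^2_0(\gamma)}\ \sup_{\varphi\in K_\beta,\,\varphi'\in K_{\beta'}}\big[(u-v,\varphi)+(v,\varphi')\big]
&=\sup_{\varphi,\varphi'}\ \inf_v\big[(u,\varphi)+(v,\varphi'-\varphi)\big]\\
&=\sup_{\varphi\in K_\beta\cap K_{\beta'}}(u,\varphi)=0\,,
\end{align*}
by Lemma~\ref{l.disjoint}. Since both sets are symmetric, we can therefore choose $v$ so that $|(u-v,\cdot)|$ is uniformly as small as we wish on $K_\beta$, and $|(v,\cdot)|$ is uniformly as small as we wish on $K_{\beta'}$.

Fix $m$ such that $\kappa/m\leq\delta^2/4$, and let $u_1,\dots,u_M$ be an orthonormal basis of the range of $P_m$. Choose $v_1,\dots,v_M$ as above, with precision $\delta/(2\sqrt M)$, and put $T=\sum_l(v_l,\cdot)\,u_l$. Then $\|(P_m-T)\varphi\|\leq\delta/2$ on $K_\beta$ and $\|T\varphi'\|\leq\delta/2$ on $K_{\beta'}$. We conclude with \eqref{e.trunc}.
\end{proof}

\paragraph{Step 3. From one star to many.} The operator $T$ need not be self-adjoint, and its norm may be very large. The point of this step is that an average of many copies of $T$ is almost normal. This asymptotic commutation of averaged one-site operators is classical in the study of mean-field quantum systems, see for instance \cite{HL73}.

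Given local operators $(A_w)_{w\in W}$, write $\mathbf A=\sum_wA_w$. If $H=\Pi_jH$, then
\begin{equation}\label{e.sector}
\sum_wI_wH=jH\,,\qquad\|\mathbf AH\|^2\leq j\sum_w\|A_wH\|^2\,.
\end{equation}
Indeed, $\mathbf A$ preserves each Hoeffding component $H_U$, and only the $j$ terms with $w\in U$ act on it. In particular, if all the $A_w$ have norm at most $a$, then $\|\mathbf AH\|\leq ja\|H\|$. Local operators at different vertices commute, so
\begin{equation}\label{e.comm}
[\mathbf A,\mathbf B]=\sum_w[A_w,B_w]\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.spec}]
Fix $\delta>0$. Let $T_w$ be the operator given by Lemma~\ref{l.T} for the type of $w$. Let $t$ be the largest norm of these operators over the finitely many types. For $j\geq1$, put $F_j=\Pi_jF$, $F'_j=\Pi_jF'$ and
\[
a_j^2=\sum_w\|(I_w-T_w)F_j\|^2,\quad b_j^2=\sum_w\|T_wF'_j\|^2,\quad d_j^2=j\|F_j\|^2,\quad d_j'^{\,2}=j\|F'_j\|^2.
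\]
(When $W$ is random, the sums over $w$ are taken inside the expectations.) Local operators commute with the projections $\Pi_j$. The regularity of $F$ and $F'$, Lemma~\ref{l.T} and \eqref{e.trunc} therefore give
\begin{equation}\label{e.sums}
\sum_ja_j^2\leq\delta^2\calL(F),\quad\sum_jb_j^2\leq\delta^2\calL(F'),\quad\sum_jd_j^2\leq\kappa\calL(F),\quad\sum_jd_j'^{\,2}\leq\kappa\calL(F').
\end{equation}

We now write $jF_j=\sum_w(I_w-T_w)F_j+\mathbf TF_j$, so that
\begin{equation}\label{e.split}
(F_j,\mathbf BF'_j)=\frac1j\Big(\sum_w(I_w-T_w)F_j,\ \mathbf BF'_j\Big)+\frac1j\big(F_j,\mathbf T^*\mathbf BF'_j\big)\,.
\end{equation}
By \eqref{e.sector}, the first term is at most $\frac1j\cdot\sqrt j\,a_j\cdot j\|F'_j\|=a_jd'_j$ in absolute value.

For the second term, we use \eqref{e.comm} twice. First, $\mathbf T^*\mathbf B=\mathbf B\mathbf T^*+\sum_w[T_w^*,B_w]$, which gives
\[
\|\mathbf T^*\mathbf BF'_j\|\leq j\,\|\mathbf T^*F'_j\|+2jt\,\|F'_j\|\,.
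\]
Second, $[T_w,T_w^*]\leq T_wT_w^*\leq t^2I_w$, which gives
\[
\|\mathbf T^*F'_j\|^2=\|\mathbf TF'_j\|^2+\big(F'_j,[\mathbf T,\mathbf T^*]F'_j\big)\leq j\,b_j^2+t^2d_j'^{\,2}\,.
\]
The second term of \eqref{e.split} is thus at most
\[
\frac{d_j}{\sqrt j}\Big(\sqrt j\,b_j+t\,d'_j+\frac{2t\,d'_j}{\sqrt j}\Big)\leq d_jb_j+\frac{3t}{\sqrt j}\,d_jd'_j
\]
in absolute value. We sum over $j>N$. By the Cauchy--Schwarz inequality and \eqref{e.sums},
\[
\big|(\Pi_{>N}F,\mathbf B\,\Pi_{>N}F')\big|\leq\Big(2\delta\sqrt\kappa+\frac{3t\kappa}{\sqrt N}\Big)\sqrt{\calL(F)\calL(F')}\,.
\]
We first choose $\delta$ small, which determines $t$, and then we take $N$ large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.spec}]
For $w\in W$, consider the bilinear form $\sum_e\int\partial_e\varphi\,\partial_e\varphi'\,d\gamma_w$, where $e$ ranges over the edges of $E_0$ in the star of $w$. This form is diagonal in the Hermite basis. Let $A_w$ be the local operator that represents its restriction to the range of $P_m$, extended by $0$. Its norm is at most $Cm$. By \eqref{e.trunc} and the Cauchy--Schwarz inequality,
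\[
\Big|\E\sum_{e\in E_0}\partial_eF\,\partial_eF'-(F,\mathbf AF')\Big|\leq\frac\kappa m\sqrt{\calL(F)\calL(F')}\,.
\]
Fix $m\geq2\kappa/\eps$. Theorem~\ref{t.spec}, applied to $B_w=A_w/(Cm)$, shows that for all large $N$,
\[
|(\Pi_{>N}F,\mathbf A\Pi_{>N}F')|\leq\frac\eps2\sqrt{\calL(F)\calL(F')}\,.
\]
By \eqref{e.sector}, we also have
\[
|(\Pi_{\leq N}F,\mathbf A\Pi_{\leq N}F')|\leq CmN\,\|\Pi_{\leq N}F\|\,\|\Pi_{\leq N}F'\|\,.
\]
Since $\mathbf A$ commutes with $\Pi_{\leq N}$, the result follows by taking $N\geq Cm$.
\end{proof}

\appendix

\section{From the covariance matrices to the overlap}\label{a.var}

We keep the notations of the proof of Theorem~\ref{t.EA}. The matrices $C$ and $C'$ are positive semi-definite, with entries in $[-1,1]$. The integration by parts below is of the same kind as in \cite{CP17}.

\begin{lem}\label{l.var}
If $n\to+\infty$ and $\E\tr(CC')=o(n^2)$, then $\E[m'\cdot Cm']+\E[m\cdot C'm]=o(n^2)$.
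\end{lem}
\begin{proof}
By symmetry, it is enough to treat the first term. The couplings in $E_0$ are $aY$, where $Y$ is a standard Gaussian vector of $\R^n$ and $a\in\{1,h\}$. Put $b=a\beta$ and $b'=a\beta'$. The couplings outside $E_0$ are never resampled, and all conditional expectations are also conditioned on them.

Fix $K\geq1$ and let $s=K/n$, with $n\geq K$. Write $Y=\sqrt{1-s}\,Y^0+\sqrt s\,Y^1$, where $Y^0$ and $Y^1$ are independent standard Gaussian vectors. Let $\bar m=\E[m'\mid Y^0]$. We have
\begin{equation}\label{e.twoparts}
m'\cdot Cm'\leq2\,\bar m\cdot C\bar m+2\,(m'-\bar m)\cdot C(m'-\bar m)\,.
\end{equation}

\emph{The first term.} The gradient of $\bar m\cdot m$ with respect to $Y^1$ is $b\sqrt s\,C\bar m$. Since $|\bar m|\leq\sqrt n$ and $|\bar m\cdot m|\leq n$, Gaussian integration by parts gives
\begin{equation}\label{e.first}
\E[\bar m\cdot C\bar m]=\frac{1}{b\sqrt s}\,\E\big[(\bar m\cdot Y^1)(\bar m\cdot m)\big]\leq\frac{n^{3/2}}{b\sqrt s}=\frac{n^2}{b\sqrt K}\,.
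\end{equation}

\emph{The second term.} Let $\widetilde Y$ be obtained from $Y$ by resampling $Y^1$, and let $\widetilde m$ be the value of $m'$ at $\widetilde Y$. By Jensen's inequality,
\[
\E\big[(m'-\bar m)\cdot C(m'-\bar m)\big]\leq\E\big[(\widetilde m-m')\cdot C(\widetilde m-m')\big].
\]
We can write $\widetilde Y-Y=-sY+\sqrt{2s-s^2}\,\xi$, where $\xi$ is a standard Gaussian vector independent of $Y$.

Identify $\tau$ with the vector $(\tau_e)_{e\in E_0}$ and put $\ell(\tau)=b'(\widetilde Y-Y)\cdot\tau$. The law of $\tau$ at $\widetilde Y$ has density $\varrho=e^\ell/\langle e^\ell\rangle$ with respect to its law at $Y$. Hence $\widetilde m-m'=\langle\varrho\,(\tau-m')\rangle$, and the Cauchy--Schwarz inequality yields
\[
(\widetilde m-m')\cdot C(\widetilde m-m')\leq\langle\varrho^2\rangle\,\big\langle(\tau-m')\cdot C(\tau-m')\big\rangle=\langle\varrho^2\rangle\tr(CC')\,.
\]
By Jensen's inequality, $\langle\varrho^2\rangle\leq\langle e^{2\ell}\rangle\langle e^{-2\ell}\rangle$. Integrating over $\xi$, we obtain
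\[
\E\big[\langle\varrho^2\rangle\mid Y\big]\leq\exp\Big(4b'K\,\frac{|Y|_1}{n}+16\,b'^{\,2}K\Big).
\]
By convexity, the second moment of the right-hand side is bounded by a constant that depends on $K$ and $b'$ but not on $n$. Since $0\leq\tr(CC')\leq n^2$, we deduce that
\[
\E\big[(m'-\bar m)\cdot C(m'-\bar m)\big]\leq C(K)\,n\,\sqrt{\E\tr(CC')}=o(n^2)\,.
\]
Together with \eqref{e.twoparts} and \eqref{e.first}, this gives $\limsup n^{-2}\,\E[m'\cdot Cm']\leq2/(b\sqrt K)$. We let $K\to+\infty$.
\end{proof}

\section{A lower bound on the local variance}\label{a.mod}

\begin{lem}\label{l.mod}
For every type $\gamma$ on $\R^k$, there exists $c>0$ such that all symmetric laws $\pi_0,\pi_1$ on $\{-1,1\}^k$ satisfy
\[
\Var_\gamma\big(\log z_{\pi_1}-\log z_{\pi_0}\big)\geq c\,|\pi_1-\pi_0|_1^2\,.
\]
\end{lem}
\begin{proof}
Below, $c_1,c_2,c_3$ are positive constants which depend only on $\gamma$ and $\beta$. Let $u=\log z_{\pi_1}-\log z_{\pi_0}$, and let $a$ be the mean of $u$ on the cube $[0,1]^k$ for the Lebesgue measure. On this cube, the density of $\gamma$ is bounded below and both $z_{\pi_0}$ and $z_{\pi_1}$ take values in $[1,e^{\beta k}]$. In particular $|a|\leq\beta k$. Since the logarithm is bi-Lipschitz on compact subsets of $]0,+\infty[$,
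\[
\Var_\gamma(u)\geq c_1\int_{[0,1]^k}(u-a)^2\,dx\geq c_2\int_{[0,1]^k}\big(z_{\pi_1}-e^az_{\pi_0}\big)^2dx\geq c_3\,|\pi_1-e^a\pi_0|_1^2\,.
\]
The last inequality holds because the $2^k$ functions $x\mapsto e^{\beta s\cdot x}$ are linearly independent on the cube. Finally, $\pi_0$ and $\pi_1$ both have mass $1$, so $|1-e^a|\leq|\pi_1-e^a\pi_0|_1$. Hence $|\pi_1-\pi_0|_1\leq2\,|\pi_1-e^a\pi_0|_1$.
\end{proof}

\end{document}
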